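# Traces and the Plancherel formula for infinite classical groups over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorin, Kerov and Vershik classified the traces of the group of almost triangular infinite matrices over a finite field and decomposed its regular representation. We solve both problems for the unitary, symplectic and orthogonal series. Unlike in type A, the Plancherel measure has no atoms. It is given by explicit determinantal point processes built from $q^{-1}$-Hermite polynomials. We also solve the Lie algebra version of the classification problem, posed by Cuenca and Olshanski for unitary groups, over a dense $G_\delta$ set of parameters.

## 1. Introduction

### 1.1. The problems and previous work

Let $\mathbb{GLB}$ be the group of invertible infinite matrices over a finite field with finitely many nonzero entries below the diagonal. Gorin, Kerov and Vershik [GKV] classified the indecomposable traces on its algebra of test functions. They wrote the regular trace as a countable sum of these. The extension to the other classical series is recorded as an open problem in [CO1, §1.2] and again in [CO2, §2].

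For those series, the finite-level theory is classical [HL, vL], and the Markov traces on Hecke algebras of type B are known [GL, Or]. I know of no earlier classification of the traces of the limit groups, and of no Plancherel formula. Theorems 1 and 2 provide both.

Cuenca and Olshanski posed a companion problem: classify the ergodic coadjoint-invariant measures. They solved it in type A [CO1], using Matveev's proof of Kerov's conjecture [Mat]. For unitary groups the best results are infinite-parameter families of examples and a mixing construction [CO2, CO3]. Theorem 3 determines the extreme rays for generic parameters. It does not settle that second problem completely.

The method resembles that of He [He]. For $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$, parabolic induction gives no product, but it gives a module over the ring of class functions of the general linear groups. A characteristic map turns this action into multiplication of symmetric functions, and induction preserves positivity. He deduces positivity statements about symmetric functions. We use the analogous modules for classical groups, which go back to [vL, SVP, CO3], to classify positive functionals.

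### 1.2. Traces

Let $k$ be a finite field, and put $v=|k|$ and $\theta=1/v$. Fix a type of form over $k$: alternating, Hermitian, or quadratic with nondegenerate polar form. Fix an anisotropic space $V_0$, possibly zero. Let $G_N$ be the isometry group of
$$V_N=V_0\perp\langle e_1,f_1\rangle\perp\dots\perp\langle e_N,f_N\rangle ,$$
where the planes are hyperbolic.

For $m\le N$, let $\mathcal P_{N,m}$ be the stabilizer of the flag
$$\langle e_N\rangle\subset\langle e_N,e_{N-1}\rangle\subset\dots\subset U=\langle e_N,\dots,e_{m+1}\rangle .$$
Its action on $U^\perp/U=V_m$ gives a surjection onto $G_m$, with kernel $\mathcal N_{N,m}$. Put
$$B_N=\mathcal P_{N,0},\qquad \mathbb P_m=\varprojlim_N\mathcal P_{N,m},\qquad \mathbb G=\bigcup_m\mathbb P_m .$$
Then $\mathbb G$ is the group of almost triangular isometries, and each $\mathbb P_m$ is compact and open. Give $\mathbb P_0$ Haar measure $1$.

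Let $\mathcal A$ be the convolution algebra of locally constant, compactly supported functions on $\mathbb G$. It is the increasing union of the algebras $\mathcal A_N\cong\mathbb C[G_N]$ of functions on $\mathbb P_N$ that factor through $G_N$. A *trace* is a linear functional with $\tau(ab)=\tau(ba)$ and $\tau(a^*a)\ge0$. It is *indecomposable* if it spans an extreme ray. The *regular trace* is $\delta(a)=a(1)$.

For a representation $\pi$ of $G_N$, put $R\pi=\operatorname{Ind}_{\mathcal P_{N+1,N}}^{G_{N+1}}\pi$. Call $\sigma\in\operatorname{Irr}G_m$ *primitive* if $m=0$ or $\sigma$ has no nonzero $\mathcal N_{m,m-1}$-fixed vector. By Lemma 4 below, the constituents $\pi^\sigma_{\lambda\mu}$ of $R^n\sigma$ are indexed by pairs of partitions with $|\lambda|+|\mu|=n$. Let $c(\sigma)\in(0,1]$ be the ratio of the degrees of the two constituents of $R\sigma$.

Let $\Lambda$ be the real algebra of symmetric functions. A *Thoma specialization* is a homomorphism $\Lambda\to\mathbb R$ given by
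$$\sum_n h_nz^n\mapsto e^{\gamma z}\prod_i\frac{1+\beta_iz}{1-\alpha_iz},$$
with nonnegative parameters and finite *mass* $\gamma+\sum_i(\alpha_i+\beta_i)$. Let $\Omega$ be the set of pairs $\omega=(\omega^+,\omega^-)$ of Thoma specializations of total mass $1$.

**Theorem 1.** *For primitive $\sigma\in\operatorname{Irr}G_m$ and $\omega\in\Omega$, the formula*
$$\tau_{\sigma,\omega}(a)=\sum_{|\lambda|+|\mu|=N-m}s_\lambda(\omega^+)\,s_\mu(\omega^-)\int_{\mathbb P_N}a(g)\operatorname{Tr}\pi^\sigma_{\lambda\mu}(g)\,dg,\qquad a\in\mathcal A_N,$$
*defines an indecomposable trace. Every indecomposable trace is proportional to exactly one of these. Every trace is uniquely of the form $\sum_\sigma\int_\Omega\tau_{\sigma,\omega}\,M_\sigma(d\omega)$, where the $M_\sigma$ are arbitrary finite positive measures.*

### 1.3. The Plancherel formula

For $I\subset\mathbb N_0=\{0,1,\dots\}$ define $\omega(I)\in\Omega$ by
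$$\alpha^+=\{(1-\theta)\theta^i:i\in I\},\qquad \alpha^-=\{(1-\theta)\theta^i:i\notin I\},$$
with all other parameters zero. Define polynomials $\mathsf H_i$ by $\mathsf H_0=1$ and
$$x\mathsf H_i=\sqrt{v^{i+1}-1}\,\mathsf H_{i+1}+\sqrt{v^i-1}\,\mathsf H_{i-1}.\tag{1.1}$$
For $c>0$ and $l\in\mathbb Z+\frac12$ put
$$\eta_l=\sqrt c\,\theta^l,\qquad x_l=\eta_l-\eta_l^{-1},\qquad \rho(l)=\mathrm{const}\cdot c^{2l}\theta^{2l^2}(\eta_l+\eta_l^{-1}),$$
normalized so that $\sum_l\rho(l)=1$. These are the $q^{-1}$-Hermite polynomials and weights studied in [IM]. Set
$$\mathbf K_c(i,j)=\sum_{l<0}\rho(l)\,\mathsf H_i(x_l)\,\mathsf H_j(x_l).$$

**Theorem 2.** *There is a probability measure $\mathbf P_c$ on subsets of $\mathbb N_0$ with $\mathbf P_c(S\subset I)=\det[\mathbf K_c(i,j)]_{i,j\in S}$ for all finite $S$. It has full support and no atoms. Moreover*
$$\delta=\sum_{m\ge0}\ \sum_{\substack{\sigma\in\operatorname{Irr}G_m\\ \text{primitive}}}\frac{\dim\sigma}{[G_m:B_m]}\int\tau_{\sigma,\omega(I)}\,\mathbf P_{c(\sigma)}(dI).$$
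*In particular, the regular representation of $\mathbb G$ has no nonzero factorial subrepresentation.*

### 1.4. Invariant measures

Let $q$ be an odd prime power and $t=1/q$. Put $\tilde P_\lambda=(-1)^{n(\lambda)}P_\lambda(\,\cdot\,;-t)$, where $P_\lambda$ is the Hall–Littlewood function and $n(\lambda)=\sum(i-1)\lambda_i$. Let $\Psi$ be the cone of linear functionals $\varphi$ on $\Lambda$ with
$$\varphi(\tilde P_\lambda)\ge0,\qquad\varphi(p_2f)=\varphi(f).$$
Classifying the ergodic coadjoint-invariant measures of the unitary groups reduces to finding the extreme rays of $\Psi$ [CO3, Problem 1.4].

Write $\hat a=a(x_1^2,x_2^2,\dots)$ for $a\in\Lambda$. By [Mat], the homomorphisms $\chi:\Lambda\to\mathbb R$ that are nonnegative on all $P_\nu(\,\cdot\,;t^2)$ are exactly those given by
$$\chi(p_k)=\gamma\,\mathbf 1_{k=1}+\sum_i\alpha_i^k+\frac{(-1)^{k-1}}{1-t^{2k}}\sum_j\beta_j^k,\tag{1.2}$$
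with $\gamma\ge0$ and nonincreasing, nonnegative, summable sequences $\alpha,\beta$. Let $\Sigma$ be the set of these with $\chi(p_1)=1$, with the topology of coordinatewise convergence of $\alpha$ and $\beta$.

A positive $\alpha_i$ is a *row parameter*, of mass $\alpha_i$. A positive $\beta_j$ is a *column parameter*, of mass $\beta_j/(1-t^2)$. List all these masses as $a_1\ge a_2\ge\cdots$, and let $N\le\infty$ be their number.

Call $\chi$ *regular* if no row parameter is repeated and no column parameter is repeated. Call $\chi\in\Sigma$ *sparse* if either $N<\infty$ and $\gamma=0$, or $N=\infty$ and
$$\liminf_m\Delta_m<\tfrac13,\qquad \Delta_m=(1-a_1-\dots-a_m)(a_1^{-1}+\dots+a_m^{-1}).$$

**Theorem 3.**

1. *Every extreme $\varphi\in\Psi$ satisfies $\varphi(\hat af)=\chi(a)\varphi(f)$ for a unique $\chi\in\Sigma$. Every $\chi\in\Sigma$ occurs.*
2. *If $\chi$ is regular, each extreme ray over $\chi$ has a parity label in $\{0,1\}^{N+1}$, defined in §4.3, and every label occurs.*
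3. *If $\chi$ is regular and sparse, the label determines the ray. Such $\chi$ contain a dense $G_\delta$ subset of $\Sigma$.*

Thus the extreme rays over a generic $\chi$ correspond bijectively to infinite binary sequences.

## 2. The characteristic map and the proof of Theorem 1

Let $\mathcal H_n(\theta,c)$ be the Hecke algebra of type $B_n$, with generators $T_0,\dots,T_{n-1}$ and quadratic relations
$$(T_0-c)(T_0+1)=0,\qquad (T_i-\theta)(T_i+1)=0\quad(i\ge1).$$
For $\theta,c>0$ it is semisimple. Its simple modules are indexed by bipartitions of $n$, and restriction to $\mathcal H_{n-1}$ removes one box in all possible ways, without multiplicity [GP, Ch. 10]. The bipartition $((n),\varnothing)$ corresponds to $T_0\mapsto c$, $T_i\mapsto\theta$. The *canonical trace* is $T_w\mapsto\mathbf 1_{w=1}$.

The next lemma is a variant of Howlett–Lehrer theory [HL]. We prove it because $\sigma$ need not be cuspidal and the orthogonal groups are disconnected.

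**Lemma 4.** *Every irreducible representation of $G_N$ occurs in $R^{N-m}\sigma$ for exactly one $m$ and one primitive $\sigma\in\operatorname{Irr}G_m$. There are isomorphisms $\operatorname{End}(R^n\sigma)\cong\mathcal H_n(\theta,c(\sigma))$, compatible with $n\mapsto n+1$, under which the normalized operator trace is the canonical trace.*

*Proof.* Given $\pi\in\operatorname{Irr}G_N$, take the least $m$ for which $\pi$ has a nonzero $\mathcal N_{N,m}$-fixed vector. Any $G_m$-constituent $\sigma$ of the fixed space is primitive, and $\pi$ occurs in $R^{N-m}\sigma=\operatorname{Ind}_{\mathcal P_{N,m}}^{G_N}\sigma$.

Now let $\sigma,\sigma'$ be primitive, of levels $m\ge m'$. Intertwiners between the two induced representations correspond to functions $F:G_N\to\operatorname{Hom}_{\mathbb C}(\sigma',\sigma)$ with
$$F(pgp')=\sigma(p)F(g)\sigma'(p'),\qquad p\in\mathcal P_{N,m},\ p'\in\mathcal P_{N,m'}.$$
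By the Bruhat decomposition, $F$ is determined by its values at lifts $\dot w$ of signed permutations of the hyperbolic planes.

Suppose that one of $\dot we_N,\dots,\dot we_{m'+1}$ lies in $V_m$, and let $b$ be the first that does. Consider the elements $g\in G_m$ that preserve $\langle b\rangle$ and act trivially on $(b^\perp\cap V_m)/\langle b\rangle$. They form a conjugate of $\mathcal N_{m,m-1}$. Each fixes the earlier vectors of the list and acts trivially on $b^\perp/\langle b\rangle$, so it lies in $\dot w\mathcal N_{N,m'}\dot w^{-1}$. Hence $\sigma(g)F(\dot w)=F(\dot w)$, and primitivity gives $F(\dot w)=0$.

Otherwise $m=m'$, and we may take $\dot w$ to be the identity on $V_m$. Then $\dot w$ commutes with $G_m$, so $F(\dot w)$ intertwines $\sigma'$ and $\sigma$. This proves the first assertion.

Take $\sigma=\sigma'$, $n=N-m$ and $\mathcal P=\mathcal P_{N,m}$. The remaining double cosets are indexed by the signed permutations $w$ of the last $n$ planes, and $F(\dot w)$ is a scalar. With $U'=\dot wU$, both projections $\mathcal P\cap\dot w\mathcal P\dot w^{-1}\to G_m$ are given by the action on
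$$(U^\perp\cap U'^\perp)/(U\cap U')=V_m .$$
So each such coset supports a function $F_w$ with $F_w(\dot w)=1$. The $F_w$ form a basis of the endomorphism algebra, and $F_w$ has operator trace zero for $w\ne1$.

Let $s_0$ exchange the lines of $e_{m+1}$ and $f_{m+1}$, and let $s_i$ exchange the planes $m+i$ and $m+i+1$. The element $\dot w$ normalizes the Levi subgroup $(k^\times)^n\times G_m$. Counting inverted root groups gives
$$|\mathcal P\dot w\mathcal P/\mathcal P|=v^{a}\,|\mathcal P\dot s_0\mathcal P/\mathcal P|^{a_0},$$
where a reduced word for $w$ has $a_0$ letters $s_0$ and $a$ other letters. These indices multiply when lengths add. Hence $F_wF_{w'}=F_{ww'}$ in that case.

For $i\ge1$, the usual computation in $\mathrm{GL}_2(k)$ gives $(F_{s_i}-v)(F_{s_i}+1)=0$. Put $T_i=-\theta F_{s_i}$. The element $F_{s_0}$ is nonzero, self-adjoint and traceless in the two-dimensional algebra $\operatorname{End}(R\sigma)$. Some real multiple $T_0$ of it therefore has eigenvalues $c$ and $-1$ with $0<c\le1$. Vanishing of the trace gives $c=c(\sigma)$.

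The braid relations survive these rescalings. We obtain a surjection from $\mathcal H_n(\theta,c)$, which is an isomorphism by dimension. The functor $R$ sends $F_w$ to $F_w$, which gives compatibility. ∎

*Proof of Theorem 1.* Let $\mathcal R(G_N)$ be the real span of $\operatorname{Irr}G_N$. By Lemma 4, the characteristic map
$$\operatorname{ch}:\bigoplus_N\mathcal R(G_N)\to\bigoplus_\sigma\Lambda\otimes\Lambda,\qquad \pi^\sigma_{\lambda\mu}\mapsto(s_\lambda\otimes s_\mu)_\sigma ,$$
is an isomorphism. By the branching rule it turns $R$ into multiplication by $\mathsf p=p_1\otimes1+1\otimes p_1$.

A trace is determined by its values $\tau(\pi)\ge0$ on minimal projections of type $\pi$ in the algebras $\mathcal A_N$. By Frobenius reciprocity, compatibility with $\mathcal A_N\subset\mathcal A_{N+1}$ says exactly that $\tau(R\pi)=\tau(\pi)$. So a trace is an arbitrary family, indexed by $\sigma$, of functionals on $\Lambda\otimes\Lambda$ that are nonnegative on all $s_\lambda\otimes s_\mu$ and invariant under multiplication by $\mathsf p$.

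This basis has nonnegative structure constants, and every basis element occurs in a power of $\mathsf p$. The Vershik–Kerov ring theorem then says that the extreme normalized functionals are exactly the multiplicative ones. By the Edrei–Thoma theorem, the Schur-nonnegative homomorphisms of $\Lambda$ are the Thoma specializations. Hence the extreme points form $\Omega$.

Finally, a nonnegative harmonic function on a branching graph has a unique integral representation over the extreme ones. See [BO] for these three standard facts. ∎

## 3. Proof of Theorem 2

Fix a primitive $\sigma$ of level $m$, and put $c=c(\sigma)$. Let $W(\lambda,\mu)$ be the canonical trace of a minimal idempotent of $\mathcal H_n(\theta,c)$ of type $(\lambda,\mu)$. A minimal projection of type $\pi$ in $\mathcal A_N$ has regular trace $\dim\pi/[G_N:B_N]$. Lemma 4 gives
$$\delta(\pi^\sigma_{\lambda\mu})=\frac{\dim\sigma}{[G_m:B_m]}\,W(\lambda,\mu).$$
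So the decomposition of $\delta$ amounts to
$$W(\lambda,\mu)=\int s_\lambda(\omega^+(I))\,s_\mu(\omega^-(I))\,\mathbf P_c(dI).\tag{3.1}$$

**Step 1: a positive Laplace expansion.** Take $r\ge\ell(\lambda),\ell(\mu)$, and put $M=2r-1$. Let $\mathcal V(\lambda,\mu)=\det[y_a^{\,i}]_{1\le a\le2r,\ 0\le i\le M}$ be the Vandermonde determinant in
$$y_a=c\,\theta^{\lambda_a+r-a},\qquad y_{r+a}=-\theta^{\mu_a+r-a}\qquad(1\le a\le r).$$
Set $W_r(\lambda,\mu)=(1-\theta)^n\,\mathcal V(\lambda,\mu)/\mathcal V(\varnothing,\varnothing)$. Hoefsmit's formula for the generic degrees [GP, §10.5] can be written as
$$W(\lambda,\mu)=\frac{W_r(\lambda,\mu)}{\prod_{(i,j)\in\lambda}E_c(r+j-i)\prod_{(i,j)\in\mu}E_{1/c}(r+j-i)},$$
where $E_c(j)=(1-\theta^j)(1+c\theta^j)$. In particular $W_r\to W$ as $r\to\infty$. Up to a factor $(1-\theta^{2r})^n$, the $W_r$ are Orellana's Markov weights [Or].

Expand $\mathcal V$ along its first $r$ rows. For a set $I$ of $r$ columns, the Laplace sign is a constant times $(-1)^{\sum_{i\in I}i}$. The last $r$ rows contribute the sign $(-1)^{\sum_{i\notin I}i}$. The product of these signs does not depend on $I$.

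The two minors are Schur alternants. Writing $\mathsf x_I=\{(1-\theta)\theta^i:i\in I\}$ and $I^c=\{0,\dots,M\}\setminus I$, we get
$$W_r(\lambda,\mu)=\sum_{|I|=r}\mathbf P^{(r)}(I)\,s_\lambda(\mathsf x_I)\,s_\mu(\mathsf x_{I^c}),\tag{3.2}$$
where $\mathbf P^{(r)}$ is the probability measure
$$\mathbf P^{(r)}(I)\propto\prod_{i\in I}c^i\prod_{\substack{i<j\\ i,j\in I}}(\theta^i-\theta^j)\prod_{\substack{i<j\\ i,j\in I^c}}(\theta^i-\theta^j).$$

**Step 2: the finite kernel.** Eliminating $I^c$ gives
$$\mathbf P^{(r)}(I)\propto\prod_{\substack{i<j\\ i,j\in I}}(\theta^i-\theta^j)^2\prod_{i\in I}w(i),\qquad w(i)=\frac{c^i}{\prod_{j\ne i}|\theta^i-\theta^j|}.$$
This is an orthogonal polynomial ensemble. It is determinantal, and its kernel $\mathbf K^{(r)}$ is the orthogonal projection onto the functions $\sqrt{w(i)}\,f(\theta^i)$ with $\deg f<r$.

Consider the operator
$$(Lf)(i)=c(1-\theta^{M-i})f(i+1)+(c-1)\theta^{M-i}f(i)+\theta^M(\theta^{-i}-1)f(i-1).$$
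It is self-adjoint for $w$, because
$$\frac{w(i+1)}{w(i)}=\frac{c(1-\theta^{M-i})}{\theta^M(\theta^{-i-1}-1)}.$$
With $\xi=\theta^i$, it sends $\xi^k$ to $(c\theta^k-\theta^{M-k})\xi^k$ plus a polynomial of lower degree. So its eigenfunctions are the orthogonal polynomials.

Symmetrize $c^{-1/2}\theta^{-M/2}L$. The result is a Jacobi matrix $J_r$ with
$$J_r(i,i)=\frac{c-1}{\sqrt c}\,\theta^{M/2-i},\qquad J_r(i,i+1)=\sqrt{(1-\theta^{M-i})(v^{i+1}-1)}.$$
Its eigenvalue in degree $k$ is $x_l$, where $l=k-M/2$. The condition $k<r$ becomes $l<0$.

Let $\rho_r(l)$ be the squared zeroth coordinate of the unit eigenvector for $x_l$. Let $\mathsf H_i^{(r)}$ be the polynomials defined by the three-term recurrence of $J_r$, with $\mathsf H_0^{(r)}=1$. Then
$$\mathbf K^{(r)}(i,j)=\sum_{l<0}\rho_r(l)\,\mathsf H_i^{(r)}(x_l)\,\mathsf H_j^{(r)}(x_l).\tag{3.3}$$

The weight $w$ is the $q$-Krawtchouk weight with base $v$ and parameter $p=\theta^M/c$. The norm formula [KLS, §14.15], which is a rational identity in the base, gives
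$$\frac{\rho_r(l+1)}{\rho_r(l)}=\theta^2\eta_l^4\,\frac{\eta_{l+1}+\eta_{l+1}^{-1}}{\eta_l+\eta_l^{-1}}\cdot\frac{E_{1/c}(M-k)}{E_c(k+1)}.\tag{3.4}$$

**Step 3: the limit.** As $r\to\infty$, the entries of $J_r$ converge to the coefficients in (1.1). Hence $\mathsf H_i^{(r)}\to\mathsf H_i$, and each moment $\sum_l\rho_r(l)x_l^{2j}=J_r^{2j}(0,0)$ stays bounded. So the $\rho_r$ are tight, and every polynomial in $x_l$ is uniformly integrable.

For fixed $l$, the ratio (3.4) tends to $\rho(l+1)/\rho(l)$. Therefore $\rho_r\to\rho$, the $\mathsf H_i$ are orthonormal for $\rho$, and (3.3) converges to $\mathbf K_c(i,j)$.

It follows that $\mathbf P^{(r)}$ converges weakly to a determinantal measure $\mathbf P_c$ with kernel $\mathbf K_c$. The integrand in (3.1) is continuous in $I$. It differs from the one in (3.2) by $o(1)$, uniformly in $I$. This proves (3.1).

**Step 4: support and atoms.** Both $\{l<0\}$ and $\{l>0\}$ are infinite. So every finite principal submatrix $\mathbf K$ of $\mathbf K_c$ has all its eigenvalues in $(0,1)$. Each cylinder probability is $\det(1-\mathbf K)$ times a principal minor of the positive definite matrix $\mathbf K(1-\mathbf K)^{-1}$. This proves full support.

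Let $l$ have law $\rho(l)\mathsf H_i(x_l)^2$, and put $Y_i=x_l/\sqrt{v^{i+1}-1}$. By (1.1),
$$\mathbb EY_i=0,\qquad 1\le\mathbb EY_i^2\le2,\qquad\sup_i\mathbb EY_i^4<\infty .$$
Hölder's inequality bounds $\mathbb E|Y_i|$ below, and the positive and negative parts of $Y_i$ have equal means. The Paley–Zygmund inequality now gives $\epsilon>0$ such that each of the events $Y_i>\epsilon$ and $Y_i<-\epsilon$ has probability at least $\epsilon$, for all $i$.

The condition $l<0$ means $x_l>\sqrt c-1/\sqrt c$. Hence $\epsilon\le\mathbf K_c(i,i)\le1-\epsilon$ for all large $i$. By Hadamard's inequality, for any finite set $S$ of large integers,
$$\mathbf P_c(S\subset I)\le(1-\epsilon)^{|S|},\qquad\mathbf P_c(S\cap I=\varnothing)\le(1-\epsilon)^{|S|}.$$
Every subset of $\mathbb N_0$ is infinite or has infinite complement, so $\mathbf P_c$ has no atoms.

A factorial subrepresentation of the regular representation would give a minimal central projection $z$ in the group von Neumann algebra. Then $a\mapsto\delta(za)$ would be an indecomposable trace dominated by $\delta$. Since $I\mapsto\omega(I)$ is injective, the uniqueness in Theorem 1 would force an atom. ∎

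## 4. Proof of Theorem 3

### 4.1. Preliminaries

Put $u=-t$ and $(u)_j=(1-u)\cdots(1-u^j)$. Unless another parameter is shown, $P_\lambda$ and $Q_\lambda=b_\lambda P_\lambda$ have parameter $u$. Here $b_\lambda=\prod_j(u)_{m_j(\lambda)}>0$, and $m_j(\lambda)$ counts the parts equal to $j$. Write $\tilde Q_\lambda=b_\lambda\tilde P_\lambda$ and $\varphi(\lambda)=\varphi(\tilde P_\lambda)$. Square brackets denote coefficients.

We use the positivity of the module action [SVP; CO3, Theorem 3.6]:

**(P)** *For all $\nu$ and $\mu$, the product $\widehat{P_\nu(\,\cdot\,;t^2)}\,\tilde P_\mu$ has nonnegative coefficients in the basis $\tilde P_\lambda$.*

We also use the Pieri and branching rules of [Mac, Ch. III], in particular
$$[P_\lambda]\,e_rP_\mu=\prod_j\binom{\lambda'_j-\lambda'_{j+1}}{\lambda'_j-\mu'_j}_u,\qquad|\lambda|=|\mu|+r.\tag{4.1}$$
Since $p_2=e_1^2-2e_2$, this determines the nonzero coefficients $[\tilde P_\lambda]\,p_2\tilde P_\mu$. With $m_j=m_j(\lambda)$, they are:

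- $(1-u^{m_j})(1-u^{m_j-1})/(1-t^2)$, if $\mu$ is obtained by lowering two parts $j$ to $j-1$;
- $t^{m_{j-1}}(1-u^{m_j})/(1+t)$, if $\mu$ is obtained by lowering one part $j$ to $j-2$.

Put $o_0=\varnothing$ and $o_1=(1)$. For $|\lambda|=2n+\varepsilon$ with $\varepsilon\in\{0,1\}$, let $d(\lambda)=[\tilde P_\lambda]\,p_2^np_1^\varepsilon$. A partition that is not a staircase has a downward move of weight at least $1-t$. A staircase other than $o_0,o_1$ has one of weight $t$. A downward path meets $O(\sqrt n)$ staircases, and $\lambda$ has $O(\sqrt n)$ distinct parts. Hence
$$d(\lambda)\ge(1-t)^ne^{-O(\sqrt n)},\qquad b_\lambda\le e^{O(\sqrt n)}.\tag{4.2}$$

For $\chi$ as in (1.2) with $\chi(p_1)\le1$, let $\Psi_\chi$ be the cone of functionals with $\varphi(\lambda)\ge0$ and $\varphi(\hat af)=\chi(a)\varphi(f)$. It splits as $\Psi^0_\chi\oplus\Psi^1_\chi$ by parity of degree. Its elements satisfy
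$$\sum_{|\lambda|=2n+\varepsilon}d(\lambda)\varphi(\lambda)=\chi(p_1)^n\varphi(o_\varepsilon).\tag{4.3}$$
Call $\varphi\in\Psi_\chi^\varepsilon$ *normalized* if $\varphi(o_\varepsilon)=1$. By (4.3), normalized functionals are pointwise bounded, uniformly in $\chi$.

Let $\varphi\in\Psi$ be extreme, and let $a=P_\nu(\,\cdot\,;t^2)$. By (P), the functional $f\mapsto\varphi(\hat af)$ lies in $\Psi$. It is dominated by a multiple of $\varphi$, because $p_1^{|\nu|}$ is a positive combination of all the $P_\mu(\,\cdot\,;t^2)$ of degree $|\nu|$. So it equals $\chi(a)\varphi$ with $\chi(a)\ge0$. The linear extension of $\chi$ is multiplicative, so $\chi\in\Sigma$.

Conversely, let $\chi\in\Sigma$, and write a normalized element of $\Psi^\varepsilon_\chi$ as an integral of normalized extreme elements of $\Psi$ [CO3, Proposition 2.3]. Their parameters $\chi'$ satisfy $\int\chi'(a)=\chi(a)$ for every $a$. Applying this to $a$ and $a^2$ shows that $\chi'=\chi$ almost surely. Thus *the extreme rays of $\Psi$ over $\chi$ are exactly the extreme rays of $\Psi_\chi$.*

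### 4.2. Removing one parameter

The next construction is related to Matveev's pole removal [Mat]. Here each removal reveals a parity. Let $x$ be a row or column parameter. We treat both cases at once, using the following notation.

| | row case | column case |
|---|---|---|
| line | row | column |
| $\langle i,j\rangle$ | $(i,j)$ | $(i,j)'$ |
| $g_n$ | $Q_{(n)}(\,\cdot\,;t^2)$ | $e_n$ |
| $\Pi(z)$ | $\sum_jQ_{(j)}z^j$ | $\sum_je_jz^j$ |
| $p_j^\sharp-p_j$ | $1$ | $(-1)^{j-1}/(1-u^j)$ |
| $\kappa_k$ | $1$ | $(-1)^{k-1}/(1-t^{2k})$ |
| $C_0$ | $1-t^2$ | $(u;u^2)_\infty$ |
| $C_1$ | $1$ | $1/(u;u)_\infty$ |

Here $(a;b)_j=\prod_{0\le i<j}(1-ab^i)$, and $\sharp$ is an algebra automorphism. Let $\iota_m\mu$ be $\mu$ with a new first line of length $m$. Extend $\iota_m$ linearly in the basis $\tilde P$.

**Two limits.** For fixed $\mu,\nu$ and homogeneous $f$, as $m\to\infty$,
$$[P_{\iota_{m'}\mu}]\,fP_{\iota_m\nu}\to[P_\mu]\,f^\sharp P_\nu,\qquad [P_\mu]\,P_{\iota_m\nu}^\sharp\to C_1\,[P_\mu]\,\Pi(1)P_\nu ,\tag{4.4}$$
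where $m'$ is determined by degree.

For $f=e_r$, the first limit follows from (4.1). A long first row gains zero or one box, with weight $1$. A long first column gains $j$ boxes, with limiting weight $1/(u)_j$. The other factors are unchanged. Multiplicativity gives the general case.

The second limit follows from the branching rule. In the row case, for large $m$, both coefficients vanish unless $\mu/\nu$ is a horizontal strip. If it is, both equal $\prod(1-u^{m_j(\mu)})$, taken over the $j$ with $m_j(\mu)=m_j(\nu)+1$. In the column case, the left side equals the coefficient (4.1) for $\mu/\nu$ divided by $(u)_{m-\mu_1'}$.

We have $n(\iota_m\mu)-n(\mu)=|\mu|$ for rows and $\binom m2$ for columns. So the first limit gives
$$p_{2k}\tilde P_{\iota_m\nu}=\iota_m(p_{2k}\tilde P_\nu)+\kappa_k\tilde P_{\iota_{m+2k}\nu}+o(1),\tag{4.5}$$
where $o(1)$ stands for boundedly many terms with coefficients tending to zero.

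**A positive kernel.** We have $\Pi(z)\Pi(-z)=\sum_n\pm\hat g_nz^{2n}$. For $n\ge1$ this gives
$$\hat g_n=\sum_{j=0}^n\xi_{n,j}\,\tilde P_{\langle2n-j,j\rangle}.\tag{4.6}$$
For rows, the Cauchy identity gives $\xi_{n,0}=1-t^2$ and $\xi_{n,j}=(1-t^2)(1+t)$ for $j\ge1$. For columns, $\xi_{n,j}=(u;u^2)_{n-j}$, by (4.1) and Gauss's identity $\sum_i(-1)^i\binom{2s}{i}_u=(u;u^2)_s$.

With $m=2n+|\lambda|-|\mu|$, statement (P) and formulas (4.4) and (4.6) give
$$K(\lambda,\mu):=\lim_{n\to\infty}[\tilde P_{\iota_m\mu}]\,\hat g_n\tilde P_\lambda=C_0\,\bigl|[P_\mu]\,\Pi(-1)P_\lambda^\sharp\bigr|.\tag{4.7}$$
By (4.1) and (4.6), the coefficients under the limit are bounded in terms of $\lambda$. They vanish unless $\mu$ is *$|\lambda|$-thin*, meaning that $\mu$ has at most $|\lambda|$ boxes outside its first line.

The second limit in (4.4), together with (P), gives
$$\lim_{m\to\infty}K(\iota_m\nu,\mu)=C_0C_1\,[\tilde P_\mu]\sum_{k\ge0}\hat g_k\tilde P_\nu .\tag{4.8}$$

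Define the formal series
$$\mathsf K_x\tilde P_\lambda=\sum_\mu x^{(|\lambda|-|\mu|)/2}K(\lambda,\mu)\tilde P_\mu .$$
Let $D=\frac2{1-t^2}\,\partial/\partial p_2$. This is the adjoint of $p_2$ for the scalar product with $\langle\tilde P_\lambda,\tilde Q_\mu\rangle=\delta_{\lambda\mu}$, so its matrix is nonnegative. We claim that
$$\mathsf K_x\,p_{2k}=(p_{2k}+\kappa_kx^k)\,\mathsf K_x,\qquad D\,\mathsf K_x=\mathsf K_x\,(D+\kappa_1/x).\tag{4.9}$$
By homogeneity we may take $x=1$. The first identity follows from (4.5), because $\hat g_n$ commutes with $p_{2k}$.

For the second, note that $b_{\iota_m\nu}/b_\nu$ has a positive limit independent of $\nu$. So the adjoint of (4.5) is
$$D\tilde P_{\iota_m\nu}=\iota_m(D\tilde P_\nu)+\kappa_1\tilde P_{\iota_{m-2}\nu}+o(1).$$
Also $D(\hat g_nf)=\hat g_nDf+2\kappa_1\hat g_{n-1}f$. Passing to the limit gives $(D+\kappa_1)\mathsf K_1=\mathsf K_1(D+2\kappa_1)$, as required.

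**Proposition 5.** *Let $x$ be the largest row parameter, or the largest column parameter, of $\chi$, and suppose that it is not repeated. Let $\chi'$ be $\chi$ with $x$ deleted. For each $\varepsilon\in\{0,1\}$, restricting $\psi\circ\mathsf K_x$ to degrees of parity $\varepsilon$ defines a continuous linear bijection*
$$\Phi:\Psi^0_{\chi'}\oplus\Psi^1_{\chi'}\to\Psi^\varepsilon_\chi .$$

*Proof.* **Estimates.** Choose $0<y<x$ larger than all other parameters of the same kind as $x$. By (1.2), $\chi'(g_n)=O(y^n)$. Adding $x$ multiplies $\sum_n\chi'(g_n)z^n$ by $(1-t^2xz)/(1-xz)$ for rows, and by $1/(xz;t^2)_\infty$ for columns. Hence
$$\chi(g_n)\sim Ax^n,\qquad A=C_0C_1\sum_k\chi'(g_k)x^{-k}>0.\tag{4.10}$$
The Pieri rule gives $\chi'(P_{\langle i,j\rangle}(\,\cdot\,;t^2))\le C\chi'(g_ig_j)=O(y^{i+j})$. Branching off $x$, with bounded branching coefficients, gives
$$\chi(P_{\langle i,j\rangle}(\,\cdot\,;t^2))\le C\sum_{i'\ge j,\ j'\ge0}x^{i+j}(y/x)^{i'+j'}=O(x^iy^j).$$

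For $\varphi\in\Psi_\chi$ and partitions $\nu,\zeta$ we have
$$\varphi(\tilde P_{2\nu+\zeta})\le\chi(P_\nu(\,\cdot\,;t^2))\,\varphi(\tilde P_\zeta),\qquad \varphi(\tilde Q_{\nu\cup\nu\cup\zeta})\le\chi(Q_\nu(\,\cdot\,;t^2))\,\varphi(\tilde Q_\zeta).$$
Indeed, $P_\lambda$ is unitriangular in the monomial functions, and $Q_\lambda$ is unitriangular in the products of one-row functions. So the displayed terms occur in the corresponding products with coefficient $\pm1$. By (P), that coefficient is $1$ and all the others are nonnegative.

Let $\mu$ be $h$-thin. In the row case, $\iota_m\mu=2\nu+\zeta$ with $\nu$ having at most two rows and $|\zeta|$ bounded in terms of $h$. The partition $\mu$ has such a decomposition with $\nu$ having at most one row. The column case is the transpose. Using (4.3) to bound the values at $\zeta$, we get
$$\varphi(\iota_m\mu)\le C_h\,\varphi(o_\varepsilon)\,x^{m/2}y^{|\mu|/2},\qquad \psi(\mu)\le C_h\,(\psi(o_0)+\psi(o_1))\,y^{|\mu|/2}\tag{4.11}$$
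for all $\varphi\in\Psi_\chi^\varepsilon$ and $\psi\in\Psi_{\chi'}$.

There are boundedly many $h$-thin partitions of each size. So the series defining $\Phi\psi$ converge absolutely and locally uniformly in $\psi$. Thus $\Phi$ is continuous, and (4.9) shows that $\Phi\psi\in\Psi_\chi^\varepsilon$.

**Surjectivity.** Fix a Banach limit $\operatorname{Lim}$. For $\varphi\in\Psi^\varepsilon_\chi$ put
$$\psi_\varphi(\mu)=A^{-1}\operatorname{Lim}_m\,x^{-m/2}\varphi(\iota_m\mu),\tag{4.12}$$
where $m$ runs over the integers with $m+|\mu|\equiv\varepsilon\pmod2$. The sequence is bounded by (4.11). By (4.5) and shift invariance, $\psi_\varphi\in\Psi_{\chi'}$.

Expand the right side of $\chi(g_n)\varphi(\lambda)=\varphi(\hat g_n\tilde P_\lambda)$, divide by $Ax^n$, and apply $\operatorname{Lim}$. By (4.11), the term indexed by $\mu$ is $O((y/x)^{|\mu|/2})$, uniformly in $n$. So the limit can be taken term by term, and $\varphi=\Phi\psi_\varphi$.

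**Injectivity.** Fatou's lemma, (4.8) and (4.10) give
$$\liminf_m x^{-m/2}(\Phi\psi)(\iota_m\nu)\ \ge\ C_0C_1\sum_kx^{-k}\psi(\hat g_k\tilde P_\nu)=A\psi(\nu).$$
Thus $\psi_{\Phi\psi}\ge\psi$ for every $\psi\in\Psi_{\chi'}$. In particular, $\Phi$ kills no nonzero element of that cone. The difference $\psi_{\Phi\psi}-\psi$ lies in the cone and is killed by $\Phi$. Hence $\psi_{\Phi\psi}=\psi$. ∎

### 4.3. Labels and existence

Suppose first that $\chi$ has no row or column parameters. Define $\varphi(p_2^np_1^\varepsilon)=\gamma^n$, and let $\varphi$ vanish on all other products of power sums. In each degree this is a nonnegative multiple of $\langle p_2^np_1^\varepsilon,\cdot\,\rangle$, so $\varphi\in\Psi_\chi^\varepsilon$.

Proposition 5 now gives $\Psi^\varepsilon_\chi\ne0$ for every regular $\chi$ with finitely many parameters. Every $\chi$ is a pointwise limit of these. Taking limits of normalized functionals shows that $\Psi_\chi^\varepsilon\ne0$ always. By the Krein–Milman theorem this cone has an extreme ray, which completes part 1.

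Let $\chi\in\Sigma$ be regular. List its parameters $x_1,x_2,\dots$ by decreasing mass, and let $\chi_m$ be $\chi$ with the first $m$ deleted. An extreme $\varphi$ over $\chi$ lies in one cone $\Psi_\chi^{\varepsilon_0}$. Applying Proposition 5 repeatedly gives extreme elements $\psi_m\in\Psi_{\chi_m}^{\varepsilon_m}$. The *label* of $\varphi$ is $(\varepsilon_0,\varepsilon_1,\dots)$. By (4.12), $\varepsilon_{m-1}-\varepsilon_m$ is the parity of the long line removed at step $m$.

Fix any proposed label. Let $\mathcal F_m$ be the set of normalized elements in the image of $\Psi_{\chi_m}^{\varepsilon_m}$ under the successive maps $\Phi$ with the prescribed parities. By Proposition 5, these are nested, nonempty, compact faces of the base of $\Psi^{\varepsilon_0}_\chi$. Their intersection has an extreme point, and this point has the given label. This proves part 2.

### 4.4. Uniqueness

Suppose that $N<\infty$ and $\gamma=0$. Then $\chi_N(p_1)=0$. By (4.3), the cone $\Psi_{\chi_N}^{\varepsilon_N}$ is the single ray supported at $o_{\varepsilon_N}$. So the label determines $\varphi$.

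Now let $N=\infty$, and consider only $m$ in an infinite set on which $\Delta_m<1/3$. Note that this forces $\gamma=0$. We use a minorization argument in the style of Doeblin.

Fix a label. Let $Z_m(\lambda,\mu)$ be the matrix of
$$\mathrm{pr}_{\varepsilon_m}\mathsf K_{x_m}\cdots\mathrm{pr}_{\varepsilon_1}\mathsf K_{x_1}\mathrm{pr}_{\varepsilon_0},$$
where $\mathrm{pr}_\varepsilon$ projects onto degrees of parity $\varepsilon$. Write $o=o_{\varepsilon_0}$ and $o'=o_{\varepsilon_m}$. By the finite case,
$$\varphi_m(\lambda)=Z_m(\lambda,o')/Z_m(o,o')\tag{4.13}$$
is a well-defined normalized functional with parameters $x_1,\dots,x_m$. Pass to a subsequence along which $\varphi_m\to\varphi_\infty$. Then $\varphi_\infty\in\Psi_\chi^{\varepsilon_0}$ is normalized.

Let $\varphi$ be any normalized extreme functional with the given label. Then
$$\varphi(\lambda)=\sum_\mu Z_m(\lambda,\mu)\psi_m(\mu).\tag{4.14}$$
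We show that the term $\mu=o'$ carries a fixed share of this sum when $\lambda=o$.

Since $D\tilde P_o=0$, iterating (4.9) shows that $\sum_\mu Z_m(o,\mu)\tilde P_\mu$ is an eigenvector of $D$. All matrices involved are nonnegative, so the rearrangements are valid. Each parameter contributes $\kappa_1/x_i=\kappa_1^2/a_i$ to the eigenvalue $L_m$. Hence
$$L_m\le(1-t^2)^{-2}\sum_{i\le m}a_i^{-1}.$$
Apply $D^n$ and take the coefficient of $\tilde P_{o'}$. For $|\mu|=2n+\varepsilon_m$ this gives
$$Z_m(o,\mu)\le\frac{b_\mu}{b_{o'}\,d(\mu)}\,L_m^n\,Z_m(o,o').$$
Combine this with (4.2), and with (4.3) for $\psi_m$, where $\chi_m(p_1)=1-a_1-\dots-a_m$. We obtain
$$1=\varphi(o)\le Z_m(o,o')\,\psi_m(o')\sum_{n\ge0}e^{O(\sqrt n)}\left(\frac{\Delta_m}{(1-t)^2(1-t^2)^2}\right)^n .$$
Since $t\le1/3$, the denominator is at least $256/729>1/3$. So the series is bounded by a constant $C$ independent of $m$.

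Keeping only the term $\mu=o'$ in (4.14) now gives $\varphi\ge\varphi_m/C$, and hence $\varphi\ge\varphi_\infty/C$. Extremality and normalization force $\varphi=\varphi_\infty$. Thus the label determines the ray, which is the limit of the explicit functionals (4.13).

It remains to prove genericity. For each $M$, consider the condition that $a_m>0$ and $\Delta_m<1/4$ for some $m\ge M$. It is open in $\Sigma$. It holds whenever $M\le N<\infty$ and $\gamma=0$, and such points are dense. Each condition $\alpha_i>\alpha_{i+1}$ or $\beta_i>\beta_{i+1}$ is also open and dense. By Baire's theorem, the intersection of all these sets is a dense $G_\delta$, and its points are regular and sparse. ∎

The classification of extreme rays over points $\chi$ that are not both regular and sparse remains open.
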